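\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm,a4paper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\nb}{\mathbf n}
\newcommand{\hb}{\mathbf h}
\newcommand{\eb}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\spc}{sp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Existence of the Twist Grain Boundary Phase\\ of Liquid Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
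Renn and Lubensky predicted in 1988 that a chiral smectic of type~II forms a twist grain boundary phase, the analogue of the Abrikosov lattice. We derive this phase from the Landau--de\,Gennes energy, with no ansatz and no periodicity assumption. The regime is that of a long pitch, a temperature just below the onset of bulk smectic order, large elastic constants and a large sample. Every minimizer is then close, around most points, to a stack of equally spaced smectic slabs separated by walls of equally spaced screw dislocations. Consecutive slabs are rotated by exactly $2\pi/N$ for an integer $N$, and the structure is a quasicrystal. We determine $N$, the aspect ratio of the dislocation array and the ground state energy.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The model}
We study the bulk structure of minimizers of the Landau--de\,Gennes energy of a chiral smectic liquid crystal \cite{dG}. A configuration consists of a complex order parameter $\psi$ and a unit vector field $\nb$, the director. The smectic layers are the level sets of the phase of $\psi$, and the zeros of $\psi$ are dislocations.

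The sample is $\Omega_L=L\Omega$, where $\Omega\subset\R^3$ is a smooth bounded domain and $L$ is large. The energy is $\mathcal E(\psi,\nb)=\mathcal G(\psi,\nb;\Omega_L)+\mathcal F(\nb)$, where
\begin{align}
\mathcal G(\psi,\nb;\mathcal O)&=\int_{\mathcal O}\Big\{|(\nabla-iq\nb)\psi|^2-\kappa^2|\psi|^2+\frac{\kappa^2}2|\psi|^4\Big\}\,dx,\\
\mathcal F(\nb)&=\int_{\Omega_L}\Big\{K_1|\Div\nb|^2+K_2|\nb\cdot\curl\nb+\tau|^2+K_3|\nb\times\curl\nb|^2\Big\}\,dx .
\end{align}
The parameter $\kappa^2$ increases as the temperature decreases, $2\pi/q$ is the preferred layer spacing, and $2\pi/\tau$ is the cholesteric pitch. We choose the unit of length so that $\tau=1$. Then $q$ is the number of layers in one pitch.

Write $x=(x',x_3)$, $\eb(\theta)=(\cos\theta,\sin\theta)$ and $\hb(x)=(\eb(x_3),0)$. By \cite{BCLP}, the unit fields on a ball that satisfy $\Div\nb=0$ and $\curl\nb+\nb=0$ are exactly the helices
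\begin{equation}\label{helix}
\hb^Q(x)=Q\hb(Q^tx),\qquad Q\in SO(3).
\end{equation}
A \emph{minimizer} will mean a minimizer of $\mathcal E$ over $H^1(\Omega_L;\C)\times\mathcal A$. Here $\mathcal A$ is any class of unit fields with divergence and curl in $L^2$ that contains the helices. One may take all such fields, as Helffer and Pan do \cite{HP}. One may also take the class of Fournais, Kachmar and Pan \cite{FKP}, namely the $H^1$ fields that agree with some helix on the boundary. The saddle-splay term, omitted above, vanishes on that class. In both cases the direct method gives a minimizer.

\subsection{The twist grain boundary phase}
De\,Gennes \cite{dG} compared twist in a smectic to the magnetic field in a superconductor. Renn and Lubensky \cite{RL} identified the counterpart of the vortex lattice and called it the twist grain boundary (TGB) phase. Screw dislocations follow the director, and the director rotates, so the dislocations cannot form a lattice of parallel lines. They should gather instead in parallel walls, between which lie slabs of almost perfect smectic. The phase was observed soon afterwards \cite{G}. A commensurate form of it, with a whole number of slabs per pitch, was later found in a tilted smectic \cite{NBN}.

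The calculations in \cite{RL,BKL} assume this geometry and optimize its parameters. Numerical simulations are reported in \cite{OU}. The rigorous theory has dealt with the location of the transition \cite{BCLP,P,R}, with the associated eigenvalue problem \cite{HK}, and with smectic order confined to the boundary \cite{A,HP,FKP}. In particular, \cite{FKP} obtains the surface energy when $q\tau/\kappa^2>1$ and the elastic constants are large, and conjectures bulk smectic order when $q\tau/\kappa^2<1$. To our knowledge, no earlier result shows that minimizers contain twist grain boundaries.

\subsection{Structure of the minimizers}
Bulk order appears when $\kappa^2$ crosses the bottom of the spectrum of $H=-(\nabla-iq\hb)^2$ in $L^2(\R^3)$. As is well known, a Fourier transform in $x'$ reduces $H$ to the Mathieu operators
\begin{equation}\label{fiber}
-\partial_z^2+|p-q\eb(z)|^2,\qquad p\in\R^2 .
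\end{equation}
Let $\lambda(|p|)$ be the lowest $2\pi$-periodic eigenvalue of \eqref{fiber}, and let $\phi_p$ be the positive eigenfunction with mean square one. Positivity of $\phi_p$ gives $H\geq\lambda_*:=\min\lambda$. For large $q$ the minimum is attained at a single point $\rho_*>0$ (Lemma~\ref{lem:mathieu}). We put $\phi=\phi_{(\rho_*,0)}$.

\begin{definition}
A {\bf TGB state} with $N\geq1$ slabs is a function
\begin{equation}\label{tgb}
u(x)=\frac1{\sqrt N}\sum_{j\in\Z/N\Z}e^{i\alpha_j}e^{ip_j\cdot x'}\phi(x_3-\theta_j),\qquad
\theta_j=\theta_0+\frac{2\pi j}N,\quad p_j=\rho_*\eb(\theta_j),
\end{equation}
with $\theta_0$ and $\alpha_j$ real. Let $\langle\cdot\rangle$ denote the mean over $\R^3$, so that $\langle|u|^2\rangle=1$. Let $\beta_q$ be the infimum of $\langle|u|^4\rangle$ over all TGB states. A TGB state that attains $\beta_q$ is called {\bf optimal}.
\end{definition}

The $j$-th term of \eqref{tgb} is a slab centered at height $\theta_j$, with flat layers normal to the director at that height. We measure the distance to the transition by
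\[
\delta=1-\lambda_*/\kappa^2 .
\]

\begin{theorem}\label{thm:main}
There exists $q_0$ such that the following holds for every $q\geq q_0$. Given $R,\eta>0$, there is $\delta_0>0$, and for each $\delta\in(0,\delta_0)$ there are $K_0$ and $L_0$, such that if
\[
\min(K_1,K_2,K_3)\geq K_0\quad\text{and}\quad L\geq L_0,
\]
then every minimizer $(\psi,\nb)$ has these two properties.
\begin{enumerate}
\item Its energy satisfies
\[
\Big|\frac{\mathcal E(\psi,\nb)}{|\Omega_L|}+\frac{\kappa^2\delta^2}{2\beta_q}\Big|\leq\eta\,\kappa^2\delta^2 .
\]
\item For all $x_0\in\Omega_L$ outside a set of measure at most $\eta|\Omega_L|$, there are $Q\in SO(3)$ and an optimal TGB state $u$ with
\begin{equation}\label{close}
\big\|\sqrt{\beta_q/\delta}\;\psi-u(Q^t\cdot)\big\|_{L^\infty(B(x_0,R))}+\|\nb-\hb^Q\|_{H^1(B(x_0,R))}\leq\eta .
\end{equation}
\end{enumerate}
\end{theorem}

The radius $R$ may be any number of pitches, and $K_0$ does not depend on the size of the sample. To describe the optimal states we need the function
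\begin{equation}\label{beta}
\beta(s)=s\Big(1+4\sum_{k\geq1}e^{-\pi k^2s^2}\Big),\qquad s>0.
\end{equation}
It has a unique minimum point $a\approx0.9762$ (Lemma~\ref{lem:LP}).

\begin{theorem}\label{thm:geom}
For large $q$, optimal TGB states exist, and each of them has the following properties. All limits are taken as $q\to\infty$.
\begin{enumerate}
\item We have $\beta_q\to\beta(a)\approx1.1718$ and $\big|N-\sqrt{2\pi q}/a\big|\leq\frac12+o(1)$.
\item Put $l_b=2\pi/N$ and $l_d=\pi/(\rho_*\sin(\pi/N))$. Then $l_b/l_d\to a^2\approx0.953$.
\item Each plane $x_3=\theta_j+l_b/2$ contains a family of lines parallel to $\hb$ and spaced $l_d$ apart, such that the zero set of $u$ consists of one smooth graph over each of these lines. Each graph stays within distance $l_b/100$ of its line. The degree of $u$ around it, oriented by $\hb$, is $\pm1$, with the same sign for all of them.
\item The function $|u|$ has no nonzero period orthogonal to the axis of the helix.
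\end{enumerate}
\end{theorem}

\begin{remark}\label{rem}~
\begin{itemize}
\item[(i)] The approximation \eqref{close} is uniform. So for small $\eta$ the zeros of $\psi$ in $B(x_0,R)$ lie in thin tubes around the rotated lines, and $\psi$ has degree $\pm1$ around each tube. The grain boundaries are thus present in the minimizer itself.
\item[(ii)] If $\kappa^2\leq\lambda_*$, the mean of $|\psi|^4$ tends to zero as $\min K_i,L\to\infty$; see Section~\ref{sec:pf}. Hence $\kappa^2=\lambda_*$ is the bulk transition. It corresponds to $q\tau/\kappa^2=1+O(1/q)$, in agreement with \cite{FKP}. The scaling there is different: the number of pitches in the sample is fixed and $q/\tau\to\infty$.
\item[(iii)] For a constant magnetic field the optimal quartic ratio is the triangular value $1.1596$, as recently proved in \cite{DS}. The limit of $\beta_q$ is strictly larger. Near onset, an arbitrarily slow rotation of the field therefore changes the leading term of the energy.
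\item[(iv)] We give no explicit values for $q_0$, $\delta_0$ and $K_0$, and our $K_0$ depends on $\delta$. The theorem describes the order on each fixed scale as $\delta\to0$. It does not assert long-range order at a fixed $\delta$.
\end{itemize}
\end{remark}

\subsection{The method}
Following Sandier and Serfaty \cite{SS}, we view a minimizer from a random point. In the limit this gives a stationary random solution of $HU=\lambda_*U$, whose horizontal frequencies lie on a circle. Two points of a circle are determined by their sum unless they are antipodal. This fact is familiar from Fourier restriction theory \cite{F,Z}, and we use it to bound $\E|U|^4$ from below by an energy of the spectral measure of $U$.

In that energy an atom interacts with itself at half the rate at which distinct nearby points interact. The spectral measure therefore prefers to be atomic, and its atoms are the slabs. We prove that the minimizing measures are exactly regular polygons with equal weights. The global part of this proof uses the one-dimensional auxiliary function of Cohn and Kumar \cite{CK}. At the spacing $a$, the bound it gives turns out to be sharp even when the weights are free.

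\section{Behavior of the director field}

We call $\psi_0\in H^1_{\rm loc}(\R^3)$ a \emph{ground state} if $|\psi_0|\leq1$ and $\psi_0$ minimizes $\mathcal G(\cdot,\hb)$ with respect to compactly supported perturbations. A ground state solves $H\psi_0=\kappa^2(1-|\psi_0|^2)\psi_0$. By elliptic estimates its gradient is bounded in terms of $q$ and $\kappa$.

\begin{lemma}\label{lem:dir}
Fix $q,\kappa,S,\eta>0$. If $\min K_i$ and $L$ are large enough, every minimizer has the following property. For all $x_1\in\Omega_L$ outside a set of measure at most $\eta|\Omega_L|$, the ball $B=B(x_1,S)$ lies in $\Omega_L$, and there are $Q\in SO(3)$ and a ground state $\psi_0$ with
\[
\|\psi-\psi_0(Q^t\cdot)\|_{L^\infty(B)}+\|\nb-\hb^Q\|_{H^1(B)}\leq\eta .
\]
\end{lemma}

\begin{proof}
A minimizer satisfies $|\psi|\leq1$, by truncation, and
\begin{equation}\label{EL}
\Delta\psi=2iq\,\nb\cdot\nabla\psi+iq(\Div\nb)\psi+q^2\psi-\kappa^2(1-|\psi|^2)\psi .
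\end{equation}
Let $e(\nb)=|\Div\nb|^2+|\curl\nb+\nb|^2$. We have $\mathcal F(\nb)\geq\min K_i\int e(\nb)$, $\mathcal G\geq-\kappa^2|\Omega_L|/2$ and $\mathcal E(\psi,\nb)\leq\mathcal E(0,\hb)=0$. So the mean of $e(\nb)$ is at most $\kappa^2/(2\min K_i)$.

Call $x_1$ $k$-regular if $B(x_1,k)\subset\Omega_L$ and $\int_{B(x_1,k)}e(\nb)\leq1/k$. The remaining points occupy a fraction at most $Ck^4\kappa^2/\min K_i+C_\Omega k/L$ of $\Omega_L$. It is thus enough to find $k$ such that the conclusion holds at every $k$-regular point of every minimizer.

If there is no such $k$, take a counterexample $(\psi_k,\nb_k)$ for each $k$ and translate the point to $0$. We use the interior estimate
\[
\|\mathbf v\|_{H^1(B(0,r))}\leq C_r\big\||\Div\mathbf v|+|\curl\mathbf v|+|\mathbf v|\big\|_{L^2(B(0,r+1))}.
\]
It shows that a subsequence of $\nb_k$ converges in $L^2_{\rm loc}(\R^3)$ to a unit field with $e=0$. This field is analytic, so it is a helix $\hb^Q$ by \eqref{helix}. Applied to $\nb_k-\hb^Q$, the estimate gives convergence in $H^1_{\rm loc}$.

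By \eqref{EL} and Caccioppoli's inequality, $\psi_k$ is bounded in $H^2_{\rm loc}$. A further subsequence converges in $H^1_{\rm loc}$ and locally uniformly. For a ball $B'$ and $\xi\in C_c^\infty(B')$, both sides of $\mathcal G(\psi_k,\nb_k;B')\leq\mathcal G(\psi_k+\xi,\nb_k;B')$ converge. The limit is therefore $\psi_0(Q^t\cdot)$ for a ground state $\psi_0$. Since translates of helices are helices, this is a contradiction.
\end{proof}

\section{Preliminaries}

From now on $q$ is large. The constants $c,C>0$ are independent of $q$, and constants that may depend on it are written $C_q$.

\subsection{Spectral estimates}
Put $\ell=\sqrt{2\pi q}$, $\T=\R/\ell\Z$ and $G(x)=e^{-\pi x^2}$. On $\T$ we define the positive even functions
\[
\varphi(x)=\ell^{-1/2}\phi(2\pi x/\ell),\qquad \chi(x)=\varphi(x)\varphi(x-\ell/2),\qquad W=\varphi^2*\varphi^2,\qquad X=\chi*\chi .
\]
Then $\int_\T\varphi^2=1$, and $\chi$ and $X$ have period $\ell/2$. Let $\eps=X(0)=\max X$.

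\begin{lemma}\label{lem:mathieu}
For large $q$ the function $\lambda$ has a unique minimum point $\rho_*$, and both $\rho_*$ and $\lambda_*$ equal $q+O(1)$. For $|x|\leq\ell/2$,
\begin{equation}\label{gauss}
\sum_{k=0}^1\big|\partial^k(\varphi-2^{1/4}G)(x)\big|+\sum_{k=0}^2\big|\partial^k(W-G)(x)\big|\leq C\ell^{-2}e^{-cx^2}.
\end{equation}
Furthermore $\eps\leq e^{-c\ell^2}$, $|X'|+|X''|\leq C\ell^2\eps$, and
\begin{equation}\label{X}
X(x)\leq C\eps e^{-cx^2}\ \text{ for }|x|\leq\ell/4,\qquad X(x)/\eps\to e^{-\pi x^2/\sqrt2}\ \text{ locally uniformly as }q\to\infty.
\end{equation}
\end{lemma}

\begin{proof}
For $p=(\rho,0)$ the operator \eqref{fiber} is $(\rho-q)^2-\partial_z^2+Y_0^2$, where $Y_0=2\omega\sin(z/2)$ and $\omega=\sqrt{\rho q}$. The two lowest periodic eigenvalues of $-\partial_z^2+Y_0^2$ are $e_0=\omega+O(1)$ and $e_1=3\omega+O(1)$ as $\omega\to\infty$ \cite[28.8.1]{DLMF}. Thus $\lambda(q)\leq q+C$, and the minimum points of $\lambda$ lie in $(q/2,2q)$. Let $\rho$ belong to this interval.

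\emph{Step 1. The eigenfunction.} On $[0,\pi]$ the function $\phi_p''=(Y_0^2-e_0)\phi_p$ changes sign once, from negative to positive, and $\phi_p'$ vanishes at both ends. Hence $Y=-\phi_p'/\phi_p\geq0$ there. The difference $Y_1=Y-Y_0$ satisfies
\[
Y_1'=(Y+Y_0)Y_1+e_0-\omega\cos(z/2),\qquad Y_1(\pi)=-2\omega .
\]
We integrate backwards from $\pi$, using $Y\geq0$, $Y_0(t)\geq2\omega t/\pi$ and $|e_0-\omega\cos(t/2)|\leq C(1+\omega t^2)$. This gives
\begin{align}
|Y_1(z)|&\leq2\omega e^{-4\omega\cos(z/2)}+C\int_z^\pi(1+\omega t^2)e^{-\omega(t^2-z^2)/\pi}\,dt\nonumber\\
&\leq2\omega e^{-4\omega\cos(z/2)}+C(z+\omega^{-1/2}).\label{ricc}
\end{align}
In particular $\int_0^\pi|Y_1|\leq C$. So for $|z|\leq\pi$,
\begin{equation}\label{wkb}
c\leq\frac{\phi_p(z)}{\phi_p(0)}\,e^{4\omega(1-\cos(z/2))}\leq C,\qquad|\phi_p'(z)|\leq Cq\,\phi_p(z).
\end{equation}

\emph{Step 2. The minimum.} Let $M_k$ be the mean of $\sin^k(z/2)\phi_p^2$. By \eqref{wkb}, $M_2\leq C/q$ and $M_4\leq C/q^2$. First and second order perturbation theory give
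\[
\lambda'(\rho)=2(\rho-q)+4qM_2,\qquad\lambda''(\rho)\geq2-\frac{32q^2M_4}{e_1-e_0}\geq2-\frac Cq .
\]
The claims on $\rho_*$ and $\lambda_*$ follow. We now take $\rho=\rho_*$, so that $\omega=q+O(1)$.

\emph{Step 3. The kernels.} For $|x|\leq\ell/4$, \eqref{ricc} reads $(\ln\varphi)'(x)=-2\pi x+O(\ell^{-2}(1+|x|^3))$. For $|x|\leq\ell/2$, \eqref{wkb} gives $\varphi(x)\leq C\varphi(0)e^{-cx^2}$ and $|\varphi'|\leq C\ell\varphi$. Using $|e^A-e^B|\leq|A-B|\max(e^A,e^B)$ and decreasing $c$, we find that $\varphi/\varphi(0)-G$ and its derivative are $O(\ell^{-2}e^{-cx^2})$. The normalization gives $\varphi(0)=2^{1/4}+O(\ell^{-2})$. The bounds on $W$ follow, because $(\sqrt2G^2)*(\sqrt2G^2)=G$ on $\R$ and one derivative can be placed on each factor.

For $|y|\leq\ell/4$, \eqref{wkb} shows that
\[
\chi(\ell/4+y)=A(y)\exp\big(-4\omega(2-\sqrt2\cos(\pi y/\ell))\big),\qquad c\leq A(y)\leq C.
\]
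Since $Y_1$ is bounded near $\pi/2$, we have $A(y)/A(0)\to1$ locally uniformly. Thus $\chi(\ell/4+y)/\chi(\ell/4)$ is at most $Ce^{-cy^2}$ and tends locally uniformly to $e^{-\sqrt2\pi y^2}$. This proves \eqref{X} and the bound on $\eps$. Finally $|\chi'|\leq C\ell\chi$, which bounds $X'$ and $X''$.
\end{proof}

\subsection{A minorant of the Gaussian}
We use the convention $\hat g(\xi)=\int g(x)e^{-2\pi ix\xi}dx$. The function $g$ below is the Hermite interpolant of \cite[Section~9]{CK}. We give a full proof, since we need its value at $0$ and the strict inequalities.

\begin{lemma}\label{lem:LP}
The function $\beta$ has a unique minimum point $a$, with $0.97<a<0.98$ and $\beta''(a)>0$. We can write $2G=g+f$, where $g$ and $f$ are continuous, even and $O(x^{-2})$ at infinity, and
\begin{enumerate}
\item $\hat g>0$ on $(-1/a,1/a)$, $\hat g=0$ elsewhere, and $\hat g(0)=\beta(a)$;
\item $f\geq0$, $f(0)=1$, and $f$ vanishes exactly on $a\Z\setminus\{0\}$.
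\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_{2n-1}=t_{2n}=n^2$ and $\Pi_k(t)=\prod_{j\geq k}(1-t/t_j)$. Let $E_j$ be independent exponential random variables of mean one, and put $Z_k=\sum_{j\geq k}E_j/t_j$. Then $Z_k\downarrow0$, and each $Z_k$ has a density with support $[0,\infty)$. We claim that for $\alpha>0$ and $t\geq0$,
\begin{equation}\label{newton}
e^{-\alpha t}=\sum_{k\geq1}\PP(Z_{k+1}\leq\alpha<Z_k)\,\Pi_{k+1}(t)+\Pi_1(t)\,\E\big[e^{-(\alpha-Z_1)t}\,\mathbf 1_{Z_1\leq\alpha}\big].
\end{equation}
Induction on $m$, with two integrations by parts, gives
\[
\prod_{n>m}\Big(1-\frac{y^2}{n^2}\Big)=c_m\int_{-1/2}^{1/2}\cos^{2m}(\pi\xi)\,e^{2\pi iy\xi}\,d\xi,\qquad c_m>0 .
\]
Each $\Pi_k(y^2)$ is a product of two such functions. It is therefore the Fourier transform of a continuous probability density that is positive exactly on $(-1,1)$. In particular $|\Pi_k(t)|\leq1$, and both sides of \eqref{newton} are bounded and continuous in $\alpha$.

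We compare their Laplace transforms at $\sigma>0$. With $R_k=\prod_{j\geq k}\frac{t_j-t}{t_j+\sigma}$, the transform of the right side is
\[
\sum_{k\geq1}\frac{R_{k+1}}{t_k+\sigma}+\frac{R_1}{\sigma+t}=\sum_{k\geq1}\frac{R_{k+1}-R_k}{\sigma+t}+\frac{R_1}{\sigma+t}=\frac1{\sigma+t}.
\]
This proves \eqref{newton}.

Given $s>0$, take $\alpha=\pi s^2$ and $t=x^2/s^2$. Twice \eqref{newton} then reads $2G=g_s+f_s$, where $g_s$ comes from the series. Since $\Pi_1(y^2)=(\sin\pi y/\pi y)^2$, the function $f_s$ is nonnegative, is $O(x^{-2})$, and vanishes exactly on $s\Z\setminus\{0\}$. Hence $\hat g_s$ is continuous. It is positive on $(-1/s,1/s)$ and zero elsewhere. For $s'>0$, Poisson summation gives
\[
\beta(s')=\sum_{k\in\Z}\hat g_s(k/s')+s'\sum_{n\neq0}f_s(ns')+s'(f_s(0)-1)\geq\hat g_s(0)+s'(f_s(0)-1),
\]
with equality at $s'=s$. Therefore $\beta'(s)=f_s(0)-1=2\PP(Z_1\leq\pi s^2)-1$, which increases strictly from $-1$ to $1$. Let $a$ be its zero, and take $g=g_a$, $f=f_a$.

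Differentiating \eqref{beta}, we find $\beta'(0.97)<-0.02$ and $\beta'(0.98)>0.01$. Every term of $\beta''(a)=4\sum_{k\ge1}(4\pi^2k^4a^3-6\pi k^2a)G(ka)$ is then positive.
\end{proof}

\subsection{Stationary fields with spectrum on a circle}\label{sec:stat}
Let $\PP$ be a Borel probability measure on $C^1(\R^3;\C)$ that is invariant and ergodic under translations in $x'$. These translations act on $L^2(\PP)$ by a strongly continuous unitary group $v\mapsto v_{x'}=e^{ix'\cdot D}v$. The spectral measure $\sigma_v$ is defined by $\E[v_{x'}\bar v]=\int e^{ip\cdot x'}d\sigma_v(p)$, and $\spc v$ denotes its support.

For $b\in C_c^\infty(\R^2)$, the operator $b(D)$ is convolution with a Schwartz function, so it preserves $L^4(\PP)$. It also follows that $\spc v$ lies in a closed set exactly when the Fourier transform of $x'\mapsto v_{x'}$ is almost surely supported in that set. Thus $\spc\bar v=-\spc v$, and $\spc(vw)\subset\spc v+\spc w$ for $v,w\in L^4$ with compact spectra. By ergodicity, eigenfunctions of $D$ have constant modulus, and for $v,w\in L^2$,
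\begin{equation}\label{factor}
\E[vw]=\E v\,\E w\qquad\text{if }\ \spc v\cap(-\spc w)\subset\{0\}.
\end{equation}

Let $\Sigma=\{|p|=\rho_*\}$. For a finite measure $\sigma\ge0$ on $\Sigma$ and $d\in\C$, write $\sigma(p)=\sigma(\{p\})$ and
\[
J(\sigma,d)=2\sigma(\Sigma)^2-\sum_p\sigma(p)^2-2\sum_p\sigma(p)\sigma(-p)+|d|^2 .
\]

\begin{lemma}\label{lem:L4}
If $v\in L^4(\PP)$ and $\spc v\subset\Sigma$, then $\E|v|^4\geq J(\sigma_v,\E v^2)$.
\end{lemma}

\begin{proof}
Put $\sigma=\sigma_v$. The number $\E|v|^4$ is the total mass of $\sigma_{v^2}$. The mass at the origin is $|\E v^2|^2$.

Let $0<|\xi|<2\rho_*$. Then $\xi=p_1+p_2$ for a unique unordered pair in $\Sigma$, and $p_1\neq\pm p_2$. Choose short closed arcs $I_k$ around $p_k$ with $I_2\cap(I_1\cup-I_1)=\emptyset$. No chord of $I_1$ is parallel to a chord of $I_2$, so $(I_1-I_1)\cap(I_2-I_2)=\{0\}$. Let $v^{(k)}=b_k(D)v$, where $b_k=1$ near $p_k$ and $b_k=0$ on $\Sigma\setminus I_k$. By \eqref{factor},
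\[
\E\Big[v^{(1)}_{x'}\,\overline{v^{(1)}}\;v^{(2)}_{x'}\,\overline{v^{(2)}}\Big]=\E\Big[v^{(1)}_{x'}\,\overline{v^{(1)}}\Big]\,\E\Big[v^{(2)}_{x'}\,\overline{v^{(2)}}\Big].
\]
So $v^{(1)}v^{(2)}$ has spectral measure $\sigma_{v^{(1)}}*\sigma_{v^{(2)}}$. The spectrum of $v-v^{(1)}-v^{(2)}$ contains neither $p_1$ nor $p_2$. Expanding the square, we get $\xi\notin\spc(v^2-2v^{(1)}v^{(2)})$. Near $\xi$ we therefore have $\sigma_{v^2}=4\sigma_{v^{(1)}}*\sigma_{v^{(2)}}=2\sigma*\sigma$. It follows that
\[
\sigma_{v^2}(\{0<|\xi|<2\rho_*\})=2\sigma(\Sigma)^2-2\sum_p\sigma(p)^2-2\sum_p\sigma(p)\sigma(-p).
\]

Finally let $p$ be an atom of $\sigma$ and $w=\mathbf 1_{\{p\}}(D)v$, so that $|w|^2=\sigma(p)$. The spectrum of $v\bar w$ lies in $\Sigma-p$, which meets $p-\Sigma$ only at $0$. By \eqref{factor}, $\E[v^2\bar w^2]=\sigma(p)^2$. Now $w^2$ is an eigenfunction with eigenvalue $2p$ and norm $\sigma(p)$. Hence $\sigma_{v^2}(2p)\geq\sigma(p)^2$. Adding the three contributions proves the lemma.
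\end{proof}

\subsection{The reduced energy}
We identify $\T$ with $\Sigma$ by $x\mapsto\rho_*\eb(2\pi x/\ell)$. An \emph{admissible pair} $(\mu,\gamma)$ consists of a finite positive measure $\mu$ and a complex measure $\gamma$ on $\T$ such that, for Borel sets $A$,
\begin{equation}\label{adm}
\gamma(A+\ell/2)=\gamma(A),\qquad|\gamma(A)|^2\leq\mu(A)\,\mu(A+\ell/2),
\end{equation}
with equality when $A$ is a point. By the Cauchy--Schwarz inequality, the total variation $|\gamma|(A)$ obeys the same bound. We define
\begin{align*}
F(\mu)&=2\iint W(x-y)\,d\mu(x)\,d\mu(y)-W(0)\sum_x\mu(x)^2,\\
P(\gamma)&=\iint_{x-y\notin\{0,\ell/2\}}X(x-y)\,d\gamma(x)\,d\bar\gamma(y).
\end{align*}
The part omitted from the last integral equals $2\eps\sum_x\mu(x)\mu(x+\ell/2)$. Fubini's theorem therefore gives
\begin{equation}\label{JQ}
\int_\T J\big(\varphi(\zeta-\cdot)^2\mu,\ \chi*\gamma(\zeta)\big)\,d\zeta=F(\mu)+P(\gamma).
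\end{equation}
We also have
\begin{equation}\label{easy}
F(\mu)\geq\iint W(x-y)\,d\mu(x)\,d\mu(y),\qquad|P(\gamma)|\leq\eps\,|\gamma|(\T)^2\leq\eps\,\mu(\T)^2 .
\end{equation}

\section{Upper bound for the energy}

To the state \eqref{tgb} we associate an admissible pair with $\mu(\T)=\ell$. The measure $\mu$ has mass $\ell/N$ at each point $x_j=\ell\theta_j/2\pi$. If $N$ is odd, $\gamma=0$. If $N$ is even, $\gamma(x_j)=(\ell/N)e^{i(\alpha_j+\alpha_{j+N/2})}$.

Apply Parseval's identity to the trigonometric polynomial $u(\cdot,x_3)^2$, grouping its frequencies as in Lemma~\ref{lem:L4}. The horizontal mean of $|u|^4$ at height $2\pi\zeta/\ell$ is then exactly the integrand in \eqref{JQ}. Thus
\begin{equation}\label{Qu}
\ell\,\langle|u|^4\rangle=F(\mu)+P(\gamma).
\end{equation}
Let $F_N$ be the value of $F$, and $P_N$ the minimum of $P$, for states with $N$ slabs. Then $\ell\beta_q=\inf_N(F_N+P_N)$.

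\begin{prop}\label{prop:ub}
For large $q$, optimal states exist and $\beta_q\leq\beta(a)+C\ell^{-2}$. If $u$ is optimal, $0<\delta\leq1/2$, and $\mathcal O$ is a smooth bounded domain, then
\begin{equation}\label{trial}
\mathcal G\big(\sqrt{\delta/\beta_q}\,u,\hb;\mathcal O\big)\leq-\frac{\kappa^2\delta^2}{2\beta_q}|\mathcal O|+C_q|\partial\mathcal O| .
\end{equation}
\end{prop}

\begin{proof}
With $s=\ell/N$ we have $F_N=\ell s\big(W(0)+2\sum_{k=1}^{N-1}W(ks)\big)$. For $s\in[1/2,2]$, \eqref{gauss} yields
\begin{equation}\label{FN}
F_N/\ell=\beta(s)+\ell^{-2}b_\ell(s)+O(e^{-c\ell^2}),\qquad\|b_\ell\|_{C^1([1/2,2])}\leq C,
\end{equation}
where $b_\ell(s)=\ell^2s\big((W-G)(0)+4\sum_{1\leq k\leq\ell/4}(W-G)(ks)\big)$. Taking $N$ nearest to $\ell/a$ and using \eqref{easy}, we get the bound on $\beta_q$.

Next, $\iint W\,d\mu\,d\mu=\|\varphi^2*\mu\|_{L^2(\T)}^2\geq\ell$. So $F_N+P_N\geq1.4\,\ell$ for $N>2\ell$, and the infimum is attained.

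For \eqref{trial} we integrate by parts and use $Hu=\lambda_*u$ and $\lambda_*-\kappa^2=-\kappa^2\delta$. The functions $|u|^2-1$ and $|u|^4-\beta_q$ have mean zero, and they are finite sums of horizontal plane waves with coefficients periodic in $x_3$. They are therefore divergences of bounded fields and contribute only boundary terms.
\end{proof}

\section{Lower bound for the energy}

\subsection{Minimizers of the reduced energy}

\begin{theorem}\label{thm:1D}
For large $q$, every admissible pair with $\mu(\T)=\ell$ satisfies $F(\mu)+P(\gamma)\geq\ell\beta_q$. Equality holds only for the pairs of optimal TGB states. For these, $\ell/N\to a$ as $q\to\infty$.
\end{theorem}

\begin{proof}
Assume that $F(\mu)+P(\gamma)\leq\ell\beta_q$. We shall show that $\mu$ consists of $N$ equal and equally spaced atoms, with $\ell/N\to a$. By \eqref{adm} the pair then belongs to a TGB state, and \eqref{Qu} gives the theorem. All terms $o(1)$ refer to $q\to\infty$ and are uniform in the pair.

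\medskip\emph{Step 1. The measure is close to a lattice everywhere.}
By \eqref{easy} and Proposition~\ref{prop:ub}, $F(\mu)\leq\ell\beta(a)+C/\ell$. Divide $\T$ into arcs $I$ of length between $1$ and $2$. Since $W\geq c$ on $[-2,2]$, \eqref{easy} gives $\sum_I\mu(I)^2\leq C\ell$.

Let $G_\ell$ and $f_\ell$ be the $\ell$-periodizations of $G$ and $f$. By \eqref{gauss} and the last bound, replacing $W$ by $G_\ell$ changes $F(\mu)$ by at most $C/\ell$. We insert $2G=g+f$, and use $f_\ell(0)\geq1$ and $\hat g(0)=\beta(a)$. With $\hat\mu_k=\int_\T e^{-2\pi ikx/\ell}d\mu$, the result is
\begin{equation}\label{defect}
\frac1\ell\sum_{k\neq0}\hat g(k/\ell)|\hat\mu_k|^2+\iint_{x\neq y}f_\ell(x-y)\,d\mu(x)\,d\mu(y)\leq\frac C\ell .
\end{equation}

View $\mu$ as a periodic measure on $\R$. If $\hat b\in C_c^\infty((-1/a,1/a))$, then \eqref{defect} and the Cauchy--Schwarz inequality give
\begin{equation}\label{flat}
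\Big|\int_\R b(x-x_0)\,d\mu(x)-\int_\R b\,dx\Big|\leq\frac1\ell\sum_{k\neq0}|\hat b(-k/\ell)|\,|\hat\mu_k|\leq C_b\,\ell^{-1/2}
\end{equation}
for every $x_0$. Choosing $b\geq0$, we see that $\mu$ has uniformly bounded mass on unit intervals.

Take any sequence of such measures with $q\to\infty$, translate them arbitrarily, and let $\mu_\infty$ be a vague limit. By \eqref{defect}, any two points of its support differ by an element of $a\Z$. So $\mu_\infty$ is carried by a set $x_*+a\Z$, and its masses are bounded. By \eqref{flat}, the Fourier transform of $\mu_\infty-a\sum_n\delta_{x_*+na}$ vanishes on $(-1/a,1/a)$. This transform is $1/a$-periodic up to a phase, so it vanishes identically. All the masses of $\mu_\infty$ thus equal $a$.

Let $I$ be an interval of length $a/2$ centered at a point of $x_*+a\Z$. Then $\mu(I)\to a$. Since $f\geq c$ on $[-a/2,a/2]$, \eqref{defect} gives $\mu(I)^2-\sum_{x\in I}\mu(x)^2\to0$. Hence $I$ contains an atom of mass $a+o(1)$.

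Call the atoms of mass greater than $a/2$ the \emph{main atoms}. List them cyclically as $x_j$, $j\in\Z/N\Z$, with masses $m_j$ and gaps $s_j=x_{j+1}-x_j$. Because the translations were arbitrary, we have proved
\begin{equation}\label{near}
\max_j\big(|m_j-a|+|s_j-a|\big)=o(1).
\end{equation}
Let $\mu_0$ be the restriction of $\mu$ to the main atoms and let $r=\ell-\mu_0(\T)$. The mean mass and the mean gap are $\bar m=(\ell-r)/N$ and $\bar s=\ell/N\to a$. Put $y=(m_j-\bar m,\,s_j-\bar s)_j\in\R^{2N}$. It remains to prove that $y=0$ and $r=0$.

\medskip\emph{Step 2. Coercivity of $F$.}
We claim that
\begin{equation}\label{coer}
F(\mu)\geq F_N+c\,(|y|^2+r).
\end{equation}
By Poisson summation, $a\sum_nG(t-na)\geq1-2\sum_{k\geq1}e^{-\pi k^2}>0.91$ for all $t$. So \eqref{gauss} and \eqref{near} give $W*\mu_0\geq0.9$. The measures $\mu_0$ and $\mu-\mu_0$ have no common atom, and therefore
\begin{equation}\label{dust}
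F(\mu)=F(\mu_0)+F(\mu-\mu_0)+4\int W*\mu_0\,d(\mu-\mu_0)\geq F(\mu_0)+3.6\,r .
\end{equation}

For a periodic sequence $s$, write $s_{j,k}=s_j+\dots+s_{j+k-1}$. A prime on a sum means that a term whose index equals the upper limit has weight $1/2$. Then $F(\mu_0)=\Phi(m,s)$, where
\[
\Phi(m,s)=W(0)\sum_{j=1}^Nm_j^2+4\sum_{j=1}^N\ \sideset{}{'}\sum_{1\leq k\leq N/2}m_jm_{j+k}W(s_{j,k}).
\]
Consider the Hessian of $\Phi$ on $\R^{2N}$ at a point whose coordinates are all $a+o(1)$. The distance from $s_{j,k}$ to $\ell\Z$ is at least $k/2$. By \eqref{gauss}, the terms with a given $k$ contribute at most $Ck^2e^{-ck^2}$ in operator norm. Up to an error $o(1)$ in that norm, we may thus replace $W$ by $G$ and all coordinates by $a$. Half the resulting Hessian, in the direction $(a\xi,\sigma)$, is $a^2$ times
\[
|\xi|^2+\sum_j\sideset{}{'}\sum_k\Big\{4G(ka)\xi_j\xi_{j+k}+4G'(ka)(\xi_j+\xi_{j+k})\sigma_{j,k}+2G''(ka)\sigma_{j,k}^2\Big\}.
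\]
Since $0.97<a<0.98$, we have $G''(ka)>0$ for all $k\geq1$, and
\[
\sum_{k\geq1}G(ka)<0.0521,\qquad\sum_{k\geq1}k|G'(ka)|<0.325,\qquad G''(a)>1.5 .
\]
The form is therefore at least $0.79|\xi|^2-2.6|\xi||\sigma|+3|\sigma|^2$. This is positive definite, since $2.6^2<4\cdot0.79\cdot3$.

By cyclic symmetry, $\nabla\Phi(\bar m,\bar s)$ is orthogonal to $y$. Taylor's formula and the bound $F_N\leq1.2\,\ell$ from \eqref{FN} now give
\[
F(\mu_0)\geq\Phi(\bar m,\bar s)+c|y|^2=(1-r/\ell)^2F_N+c|y|^2\geq F_N-2.4\,r+c|y|^2 .
\]
With \eqref{dust} this proves \eqref{coer}. Since $\ell\beta_q\leq F_N+P_N$, we obtain
\begin{equation}\label{key}
c\,(|y|^2+r)+P(\gamma)\leq P_N .
\end{equation}

\medskip\emph{Step 3. Antipodal atoms.}
Write $O^*(t)$ for a quantity bounded in modulus by $C\ell^Ct$. Recall that $\eps\leq e^{-c\ell^2}$. By \eqref{key} and \eqref{easy}, $|y|^2+r=O^*(\eps)$. Thus $s_{j,k}=k\bar s+O^*(\sqrt\eps)$ for $k\leq N$, and $x_j$ and $x_{j+k}$ can be antipodal only if $k=N/2$.

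Let $\gamma_0$ be the restriction of $\gamma$ to the main atoms whose antipodes are also main atoms. Let $A$ be the complement of the set of main atoms. Then $\gamma-\gamma_0$ is carried by $A\cup(A+\ell/2)$, and \eqref{adm} gives
\begin{equation}\label{rest}
|\gamma-\gamma_0|(\T)\leq2\sqrt{\ell r}.
\end{equation}
If $N$ is odd, then $\gamma_0=0$, $P_N=0$ and $|P(\gamma)|\leq4\eps\ell r$. In this case \eqref{key} gives $y=0$ and $r=0$.

Suppose from now on that $N=2M$. Put $d_j=\gamma_0(x_j)$ for $j\in\Z/M\Z$, and $X_k=X(k\bar s)$. By \eqref{X} and $\pi a^2/\sqrt2>2$,
\begin{equation}\label{nn}
X_1\geq c\,\eps,\qquad\sum_{2\leq k\leq M/2}k^2X_k\leq X_1/10 .
\end{equation}
Let $\mathsf X$ be the circulant $M\times M$ matrix with entries $X_{j-k}$ off the diagonal and zeros on it. Let $-\eps_1$ be its lowest eigenvalue. Testing with $(1,-1,0,\dots,0)$ gives $\eps_1\geq X_1$, and clearly $\eps_1\leq M\eps$. A circulant matrix has a basis of eigenvectors whose entries have modulus one. Hence $P_N=-4M\bar s^2\eps_1$. On the other hand, \eqref{rest} and \eqref{adm} yield
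\[
P(\gamma)=4\langle\mathsf Xd,d\rangle_{\C^M}+O^*(\eps^{3/2}),\qquad|d_j|^2\leq\bar s^2+O^*(\sqrt\eps).
\]
If some $d_j$ were zero, we would get $P(\gamma)\geq P_N+4\bar s^2\eps_1+O^*(\eps^{3/2})>P_N$, contrary to \eqref{key}. So $x_{j+M}=x_j+\ell/2$ for all $j$. It follows that $|d_j|^2=m_jm_{j+M}$ and $A=A+\ell/2$, and \eqref{rest} improves to $|\gamma-\gamma_0|(\T)\leq r$.

\medskip\emph{Step 4. The phases.}
Define the $M$-periodic sequence $t_j\in[-\pi,\pi]$ by $\arg(d_{j+1}/d_j)=\pi+t_j$ modulo $2\pi$. Then $P(\gamma)=\Psi(m,s,t)+O^*(\eps r)$, where
\[
\Psi(m,s,t)=4\sum_{j=1}^N\ \sideset{}{'}\sum_{1\leq k\leq M/2}(-1)^k\sqrt{m_jm_{j+M}m_{j+k}m_{j+k+M}}\;X(s_{j,k})\cos t_{j,k}.
\]
The first and second derivatives of $\Psi$ are $O^*(\eps)$. Put $\Psi_0(t)=\Psi(\bar s,\bar s,t)$. Then $P_N$ is the minimum of $\Psi_0$ under the constraint $\sum_{j=1}^M(\pi+t_j)\in2\pi\Z$, which our $t$ satisfies. By \eqref{key}, $\Psi_0(t)\leq P_N+O^*(\eps^{3/2})$.

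We have $1-\cos t_{j,k}\leq k\sum_{n=j}^{j+k-1}(1-\cos t_n)$. So for every $t$, \eqref{nn} places $\Psi_0(t)-\Psi_0(0)$ between $0.9$ and $1.1$ times
\[
8\bar s^2X_1\sum_{j=1}^M(1-\cos t_j).
\]
One of the constant sequences $0$ and $\pi/M$ satisfies the constraint. Comparing with it gives $\sum_j(1-\cos t_j)\leq C/M$ for our $t$. In particular $\max|t_j|\leq1$.

On that cube the Hessian of $\Psi_0$ is at least $8\bar s^2X_1(\cos1-0.1)\geq c\,\eps$, again by \eqref{nn}. Let $\bar t$ be the constant sequence with the same mean as $t$. It satisfies the constraint, and $\nabla\Psi_0(\bar t)$ is orthogonal to $t-\bar t$. Therefore
\[
\Psi_0(t)\geq P_N+c\,\eps|t-\bar t|^2 .
\]
By cyclic symmetry, $y\cdot\nabla_{m,s}\Psi(\bar m,\bar s,\bar t)=0$. We expand $\Psi(\cdot,\cdot,t)$ at $(\bar m,\bar s)$ and use $\bar s-\bar m=r/N$ to obtain
\[
P(\gamma)\geq P_N+c\,\eps|t-\bar t|^2-C\ell^C\eps\big(|y||t-\bar t|+|y|^2+r\big)\geq P_N-C\ell^C\eps\,(|y|^2+r).
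\]
For large $q$, \eqref{key} now forces $y=0$ and $r=0$.
\end{proof}

\subsection{Invariant solutions of the linear equation}
Let $R_t$ be the rotation by the angle $t$ about the third axis, and put $T_yx=y+R_{y_3}x$ for $y\in\R^3$. These rigid motions preserve $\hb$, and $T_yT_x=T_{T_yx}$. Composition with $T_y$ commutes with $H$ and maps optimal TGB states to optimal TGB states.

\begin{theorem}\label{thm:rigid}
Let $q$ be large. Let $U$ be a random element of $C^1(\R^3;\C)$ whose law is invariant under $U\mapsto U\circ T_y$ for every $y$. Assume that $HU=\lambda_*U$ almost surely, that $\E|U(0)|^4<\infty$, and that $m=\E|U(0)|^2>0$. Then
\[
\E|U(0)|^4\geq\beta_q\,m^2 .
\]
If equality holds, $U/\sqrt m$ is almost surely an optimal TGB state.
\end{theorem}

\begin{proof}
The moments of $|U(x)|$ do not depend on $x$. Decompose the law of $U$ into components $\PP'$ that are ergodic under horizontal translations. By elliptic estimates, for almost every component all local $C^k$ norms of $U$ belong to $L^4(\PP')$. Thus $v(z)=U(0,0,z)$ is a smooth curve in $L^4(\PP')$, and in $L^2(\PP')$ it solves
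\[
-v''+|D-q\eb(z)|^2v=\lambda_*v .
\]
By Fatou's lemma, almost every component also satisfies
\begin{equation}\label{growth}
\liminf_{Z\to\infty}Z^{-2}\int_{-Z}^Z\|v(z)\|^2\,dz=0,
\end{equation}
where $\|\cdot\|$ is the norm of $L^2(\PP')$. Fix such a component.

\medskip\emph{Step 1. Representation.} For $\Lambda>\rho_*$ put $V(z)=\phi_D(z)^{-1}\mathbf 1_{\{|D|\leq\Lambda\}}v(z)$. This is well defined, since $\phi_p(z)$ is smooth and bounded below for $|p|\leq\Lambda$. The equation becomes
\[
-(\phi_D^2V')'+(\lambda(|D|)-\lambda_*)\phi_D^2V=0 .
\]
Test it with $\xi^2V$, where $\xi$ is a cut-off supported in $[-Z,Z]$ and equal to $1$ on $[-Z/2,Z/2]$. We get
\[
\int_{-Z/2}^{Z/2}\Big(\|\phi_DV'\|^2+\|(\lambda(|D|)-\lambda_*)^{1/2}\phi_DV\|^2\Big)dz\leq\frac C{Z^2}\int_{-Z}^Z\|v\|^2\,dz .
\]
By \eqref{growth}, $V$ is constant and its spectrum lies in $\Sigma$. Since $\Lambda$ is arbitrary, there is $w\in L^2(\PP')$ with
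\[
v(z)=\ell^{-1/2}\phi_D(z)\,w,\qquad\spc w\subset\Sigma .
\]

\emph{Step 2. The inequality.} For $A\subset\T\simeq\Sigma$ let $w_A=\mathbf 1_A(D)w$. Put $\mu=\sigma_w$ and
\[
\gamma(A)=\E'[w_A\,w]=\E'[w_A\,w_{A+\ell/2}].
\]
This pair is admissible. Indeed, \eqref{adm} follows from the Cauchy--Schwarz inequality. If $A$ is a point, then $|w_A|$ and $w_Aw_{A+\ell/2}$ are translation invariant, hence constant, which gives the required equality.

At $z=2\pi\zeta/\ell$ we have $\sigma_{v(z)}=\varphi(\zeta-\cdot)^2\mu$ and $\E'v(z)^2=\chi*\gamma(\zeta)$. The mean of $\E'|v(z)|^2$ over $[0,2\pi]$ is $m'=\mu(\T)/\ell$. Lemma~\ref{lem:L4}, \eqref{JQ}, Theorem~\ref{thm:1D} and homogeneity give
\[
\frac1{2\pi}\int_0^{2\pi}\E'|v(z)|^4\,dz\geq\frac{F(\mu)+P(\gamma)}\ell\geq\beta_q\,m'^2 .
\]
We average over the components and apply Jensen's inequality to get $\E|U(0)|^4\geq\beta_qm^2$.

\medskip\emph{Step 3. Equality.} If equality holds, then for almost every component $m'=m$, and $(\mu,\gamma)/m$ is the pair of an optimal state. So $w=\sum_{j=1}^Nw_j$ with $Dw_j=p_jw_j$ and $|w_j|^2=m\ell/N$. Almost surely,
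\[
U(x)=\ell^{-1/2}\sum_jw_j\,e^{ip_j\cdot x'}\phi(x_3-\theta_j)
\]
for all rational $x$, and hence for all $x$. When $N$ is even we also have $w_jw_{j+N/2}=\gamma(x_j)$. Thus $U/\sqrt m$ is a TGB state with the pair $(\mu,\gamma)/m$, and it is optimal by \eqref{Qu}.
\end{proof}

\section{Proof of the main theorems}\label{sec:pf}

\subsection{Proof of Theorem~\ref{thm:main}}
Fix a large $q$. We first treat ground states.

\begin{prop}\label{prop:gs}
Given $R,\eta>0$, there is $\delta_0>0$ with the following property. Let $0<\delta<\delta_0$, let $\psi$ be a ground state, and let $B$ be any ball of radius $S=\delta^{-3}$. Then
\[
\Big|\frac1{\delta^2|B|}\int_B|\psi|^4\,dx-\frac1{\beta_q}\Big|\leq\eta .
\]
Moreover, for all $y\in B$ outside a set of measure at most $\eta|B|$, there is an optimal TGB state $u$ with $\|\sqrt{\beta_q/\delta}\,\psi-u\|_{L^\infty(B(y,R))}<\eta$.
\end{prop}

\begin{proof}
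Since $\psi$ and $\nabla\psi$ are bounded, boundary terms and cut-offs in a shell of unit width cost at most $C_qS^2$. Multiplying the equation by $\bar\psi$ gives
\begin{equation}\label{virial}
\Big|\mathcal G(\psi,\hb;B)+\frac{\kappa^2}2\int_B|\psi|^4\Big|\leq C_qS^2 .
\end{equation}
We apply $H\geq\lambda_*$ to a cut-off of $\psi$ and combine the result with \eqref{virial}:
\begin{equation}\label{L4L2}
\int_B|\psi|^4\leq\delta\int_B|\psi|^2+C_qS^2 .
\end{equation}
We may also replace $\psi$ inside $B$ by the trial state of \eqref{trial}, interpolating in the shell. Minimality and \eqref{virial} then give $\int_B|\psi|^4\geq\delta^2|B|/\beta_q-C_qS^2$.

Let $y$ be uniformly distributed in $B$, and put $U_\delta=\delta^{-1/2}\psi\circ T_y$. The last two inequalities read
\begin{equation}\label{moments}
\beta_q^{-1}-C_q\delta\leq\E|U_\delta(0)|^4\leq\E|U_\delta(0)|^2+C_q\delta .
\end{equation}
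In particular $\E|U_\delta(0)|^4$ is bounded.

For fixed $x$, the map $y\mapsto T_yx$ preserves Lebesgue measure and moves each point by $|x|$. So the laws of $U_\delta\circ T_x$ and $U_\delta$ differ by at most $C|x|/S$ in total variation. Since $|U_\delta|^4\leq\delta^{-2}$, the moments $\E|U_\delta(x)|^4$ are bounded locally uniformly in $x$. Furthermore
\begin{equation}\label{eqU}
(H-\lambda_*)U_\delta=\kappa^2\delta\,(1-|U_\delta|^2)U_\delta,\qquad|HU_\delta|\leq\kappa^2|U_\delta| .
\end{equation}
Interior estimates bound the fourth moments of the local $W^{2,4}$ norms of $U_\delta$. The laws of $U_\delta$ are therefore tight in $C^1(\R^3;\C)$.

Take any sequence $\delta\to0$, with any ground states and balls, and let $U$ be a limit in law along a subsequence. The law of $U$ is invariant under every $T_x$. The right side of the equation in \eqref{eqU} tends to zero in expected $L^1_{\rm loc}$ norm, so $HU=\lambda_*U$ almost surely. By uniform integrability, $\E|U_\delta(0)|^2\to m:=\E|U(0)|^2$.

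Now \eqref{moments} and Fatou's lemma give $m\geq1/\beta_q$ and $\E|U(0)|^4\leq m$. With Theorem~\ref{thm:rigid},
\[
m\leq\beta_qm^2\leq\E|U(0)|^4\leq m .
\]
Hence $m=1/\beta_q$, and $\sqrt{\beta_q}\,U$ is almost surely an optimal state. By \eqref{moments}, $\E|U_\delta(0)|^4\to1/\beta_q$. The functions at distance less than $\eta$ from an optimal state in $L^\infty(B(0,R))$ form an open set. So $\sqrt{\beta_q}\,U_\delta$ belongs to this set with probability tending to one. The sequence was arbitrary, and the proposition follows.
\end{proof}

Apply the proposition with a small $\eta'$ in place of $\eta$, and fix $\delta<\delta_0$. Then apply Lemma~\ref{lem:dir} with radius $S+R$ and tolerance $\eta'\delta^2$. This determines $K_0$.

Let $x_1$ be a point at which the conclusion of that lemma holds. On $B(x_1,S)$, the mean of $\delta^{-2}|\psi|^4$ is within $C\eta'$ of $1/\beta_q$. Also, \eqref{close} holds with error $C\eta'$ for all $x_0$ outside a fraction $\eta'$ of this ball. We integrate these two statements over $x_1$, using $|\psi|\leq1$ for the exceptional $x_1$. The points within distance $S$ of $\partial\Omega_L$ are negligible for large $L$. We obtain \eqref{close}, with error $C\eta'$, outside a set of measure $C\eta'|\Omega_L|$, and
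\[
\Big|\frac1{\delta^2|\Omega_L|}\int_{\Omega_L}|\psi|^4\,dx-\frac1{\beta_q}\Big|\leq C\eta' .
\]
Varying $\psi$ to $(1+t)\psi$ shows that $\mathcal G(\psi,\nb;\Omega_L)=-\frac{\kappa^2}2\int_{\Omega_L}|\psi|^4$. Since $\mathcal F\geq0$, this gives the lower bound for $\mathcal E(\psi,\nb)$. The upper bound is \eqref{trial} with $\mathcal O=\Omega_L$. Choosing $\eta'=\eta/C$ completes the proof.\qed

\medskip
Inequality \eqref{L4L2} holds for every $S\geq1$, and also for $\delta\leq0$. In that case it bounds the mean of $|\psi|^4$ on $B$ by $C_q/S$, and the same averaging proves Remark~\ref{rem}(ii).

\subsection{Proof of Theorem~\ref{thm:geom}}

\subsubsection*{Step 1. The number of slabs}
Optimal states exist by Proposition~\ref{prop:ub}, and $\ell/N\to a$ by Theorem~\ref{thm:1D}. Then \eqref{FN} and \eqref{easy} give $\beta_q\to\beta(a)$. Let $N'$ be an integer nearest to $\ell/a$. Since $b_\ell(\ell/N)-b_\ell(\ell/N')\to0$, optimality gives
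\[
\beta(\ell/N)-\beta(a)\leq\beta(\ell/N')-\beta(a)+o(\ell^{-2}).
\]
We have $\beta''(a)>0$ and $\ell/N-a=(a/N)(\ell/a-N)$. Hence $|N-\ell/a|\leq\frac12+o(1)$. Finally
\[
\frac{l_b}{l_d}=\frac{2\rho_*\sin(\pi/N)}N=(1+o(1))\frac{\ell^2}{N^2}\to a^2 .
\]

\subsubsection*{Step 2. The dislocations}
The vector $p_{j+1}-p_j$ has length $2\pi/l_d$ and is orthogonal to $\eb(\theta_j+l_b/2)$. In the layer $\theta_j\leq x_3\leq\theta_{j+1}$ we use the coordinates
\[
t=x'\cdot\eb(\theta_j+l_b/2),\qquad2\pi\xi=(p_{j+1}-p_j)\cdot x'+\alpha_{j+1}-\alpha_j-\pi,\qquad\zeta=(x_3-\theta_j)/l_b .
\]
The lines in the theorem are $\{\xi\in\Z,\ \zeta=1/2\}$. Fix $t$ and an integer $n$, and consider the rectangle $|\xi-n|\leq1/2$, $0\leq\zeta\leq1$. We claim that for large $q$ it contains exactly one zero of $u$. We claim further that this zero is nondegenerate, that its Jacobian has a fixed sign, and that $|\xi-n|$ and $|\zeta-1/2|$ are less than $1/500$ there.

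Take any sequence of optimal states with $q\to\infty$, and any $j$, $t$, $n$. Shift $\xi$ so that $n=0$, and let $u_k$ be the $k$-th term of \eqref{tgb}. The phase of $u_{j+k}/u_j$ is affine in $\xi$. Its slope is at most $2\pi|k|$ in modulus and tends to $2\pi k$. The modulus of this quotient is $\varphi(\bar s(\zeta-k))/\varphi(\bar s\zeta)$, with $\bar s=\ell/N$. Put $\alpha=\pi a^2>2.95$. By \eqref{gauss}, along a subsequence $u/u_j$ converges in $C^1$ on the rectangle to
\[
\Theta(w)=\sum_{k\in\Z}c_k\,e^{-\alpha k(k-1)}w^k,\qquad w=e^{2\alpha(\zeta-1/2)+2\pi i\xi},
\]
where $|c_k|=1$, $c_0=1$ and $c_1=-1$.

Note that $2\sum_{k\geq1}e^{-\alpha k^2}<0.11$. So the term $k=0$ dominates the sum of the others on $|w|=e^{-\alpha}$, and the term $k=1$ does so on $|w|=e^\alpha$. By the argument principle, $\Theta$ has exactly one zero in the closed annulus between these circles, and it is simple. On $|w-1|=0.01$ we have $|\Theta(w)-(1-w)|<0.006$. By Rouch\'e's theorem the zero satisfies $|w-1|<0.01$, so that $|\xi|$ and $|\zeta-1/2|$ are less than $1/500$. Since $\Theta$ is holomorphic, the sign of its Jacobian does not depend on the $c_k$.

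All these properties are stable under $C^1$ convergence, which proves the claim. The implicit function theorem shows that the zero depends smoothly on $t$. This gives assertion~3.

\subsubsection*{Step 3. Absence of periods}
At height $\theta_j+l_b/2$, consider the coefficient of $e^{i(p_{j+1}-p_j)\cdot x'}$ in $|u|^2$. It has one term of modulus $\phi(\pi/N)^2/N$. When $N$ is even it has one more, of the smaller modulus $\phi(\pi-\pi/N)^2/N$. The coefficient is therefore not zero.

If $h\in\R^2$ is a period of $|u|$, the numbers $k_j=h\cdot(p_{j+1}-p_j)/2\pi$ must then be integers. They satisfy $k_{j+1}+k_{j-1}=2\cos(2\pi/N)\,k_j$. For $N\geq7$ the number $\cos(2\pi/N)$ is irrational. So every $k_j$ vanishes, and $h=0$.\qed

\begin{thebibliography}{99}

\bibitem{A} Y. Almog. Thin boundary layers of chiral smectics. {\it Calc. Var. PDE} {\bf 33} (2008), 299--328.

\bibitem{BCLP} P. Bauman, M. C. Calderer, C. Liu and D. Phillips. The phase transition between chiral nematic and smectic A$^*$ liquid crystals. {\it Arch. Rational Mech. Anal.} {\bf 165} (2002), 161--186.

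\bibitem{BKL} I. Bluestein, R. D. Kamien and T. C. Lubensky. Dislocation geometry in the TGB$_A$ phase: linear theory. arXiv:cond-mat/0101270.

\bibitem{CK} H. Cohn and A. Kumar. Universally optimal distribution of points on spheres. {\it J. Amer. Math. Soc.} {\bf 20} (2007), 99--148.

\bibitem{dG} P. G. de\,Gennes. An analogy between superconductors and smectics A. {\it Solid State Commun.} {\bf 10} (1972), 753--756.

\bibitem{DS} G. Di Fratta and V. V. Slastikov. The triangular Abrikosov constant and the Thomas--Fermi $\Gamma$-limit of rotating Bose--Einstein condensates. arXiv:2611.17543.

\bibitem{F} C. Fefferman. Inequalities for strongly singular convolution operators. {\it Acta Math.} {\bf 124} (1970), 9--36.

\bibitem{FKP} S. Fournais, A. Kachmar and X.-B. Pan. Existence of surface smectic states of liquid crystals. arXiv:1602.06241.

\bibitem{G} J. W. Goodby, M. A. Waugh, S. M. Stein, E. Chin, R. Pindak and J. S. Patel. Characterization of a new helical smectic liquid crystal. {\it Nature} {\bf 337} (1989), 449--452.

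\bibitem{HK} B. Helffer and A. Kachmar. Helical magnetic fields and semi-classical asymptotics of the lowest eigenvalue. {\it Doc. Math.} {\bf 28} (2023), 857--901.

\bibitem{HP} B. Helffer and X.-B. Pan. Reduced Landau--de Gennes functional and surface smectic state of liquid crystals. {\it J. Funct. Anal.} {\bf 255} (2008), 3008--3069.

\bibitem{NBN} L. Navailles, P. Barois and H. T. Nguyen. X-ray measurement of the twist grain boundary angle in the liquid crystal analog of the Abrikosov phase. {\it Phys. Rev. Lett.} {\bf 71} (1993), 545--548.

\bibitem{DLMF} {\it NIST Digital Library of Mathematical Functions}, Chapter 28, Mathieu functions and Hill's equation.

\bibitem{OU} H. Ogawa and N. Uchida. Numerical simulation of the twist-grain-boundary phase of chiral liquid crystals. {\it Phys. Rev. E} {\bf 73} (2006), 060701.

\bibitem{P} X.-B. Pan. Landau--de Gennes model of liquid crystals and critical wave number. {\it Comm. Math. Phys.} {\bf 239} (2003), 343--382.

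\bibitem{R} N. Raymond. Contribution to the asymptotic analysis of the Landau--de Gennes functional. {\it Adv. Differential Equations} {\bf 15} (2010), 159--180.

\bibitem{RL} S. R. Renn and T. C. Lubensky. Abrikosov dislocation lattice in a model of the cholesteric--to--smectic-A transition. {\it Phys. Rev. A} {\bf 38} (1988), 2132--2147.

\bibitem{SS} E. Sandier and S. Serfaty. From the Ginzburg--Landau model to vortex lattice problems. {\it Comm. Math. Phys.} {\bf 313} (2012), 635--743.

\bibitem{Z} A. Zygmund. On Fourier coefficients and transforms of functions of two variables. {\it Studia Math.} {\bf 50} (1974), 189--201.

\end{thebibliography}
\end{document}
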